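# Integral mirror symmetry for Batyrev–Borisov pairs: K-theory, periods and Hosono's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every Batyrev–Borisov mirror pair of Calabi–Yau complete intersections, we construct an explicit isomorphism between the integral topological K-homology of one member and the K-theory of the other. It includes torsion, non-toric classes and twisted sectors. Under it, the period of every cycle equals the hypergeometric central charge of the mirror class. This proves the K-theoretic mirror conjecture for these pairs, Hosono's central charge conjecture for compact toric complete intersection threefolds, and the hyperplane conjecture for complete intersections.

## 1. Introduction

### 1.1 Setting

Let $\bar N,\bar M$ be dual lattices of rank $d$. Let $\nabla_1,\dots,\nabla_r\subset\bar N_{\mathbb R}$ and $\Delta_1,\dots,\Delta_r\subset\bar M_{\mathbb R}$ be dual nef partitions [BB3], with $n=d-r\ge1$. Write $\mathbf e(x)=e^{2\pi\mathrm ix}$.

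Let $\bar\Sigma$ be any projective simplicial refinement of the fan over the faces of $\operatorname{Conv}(\bigcup\nabla_q)$ whose rays are generated by lattice points $\bar v_i$ $(i\in\bar I)$ of this polytope. Partition $\bar I=\bigsqcup I_q$ according to which $\nabla_q$ contains $\bar v_i$. Let $\mathbb P$ be the toric Deligne–Mumford stack of $\bar\Sigma$, with toric divisors $D_i$. The divisors $L_q=\sum_{i\in I_q}D_i$ are nef and Cartier. Let $\iota:Y\hookrightarrow\mathbb P$ be a transverse complete intersection of $L_1,\dots,L_r$.

Any such choice for the $\Delta_q$ gives $\check{\mathbb P}$ and $\check L_q$. The mirror family $\check Y_a\subset\check{\mathbb P}$ is cut out by the sections $W_q-1$ of $\check L_q$ and has volume form $\Omega_a$, where
$$W_q=\sum_{i\in I_q}a_iz^{\bar v_i},\qquad \Omega_a=\operatorname{Res}\frac{d\log z_1\wedge\dots\wedge d\log z_d}{\prod_q(W_q-1)}.$$
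We work near the large complex structure limit: $\log a$ lies in a convex neighbourhood of $-R\psi+\mathrm i\mathbb R^{\bar I}$, where $\sum\psi_iD_i$ is ample and $R\gg0$.

Put $\hat D=D/2\pi\mathrm i$ and $d_q=\sum_{i\in I_q}l_i$. The Hosono–Lian–Yau series is
$$B(a)=\sum_l\frac{\prod_q\Gamma(1+d_q+\hat L_q)}{\prod_{i\in\bar I}\Gamma(1+l_i+\hat D_i)}\prod_{i\in\bar I}a_i^{l_i+\hat D_i}\,\mathbf 1_l.\tag{1.1}$$
The sum is over $l\in\mathbb Q^{\bar I}$ with $\sum l_i\bar v_i=0$ and $\{i:l_i\notin\mathbb Z_{\ge0}\}\in\bar\Sigma$. These conditions force $d_q\in\mathbb Z_{\ge0}$. The class $\mathbf 1_l$ is the unit of the component $\mathbb P_l$ of the inertia stack on which $\operatorname{ch}\mathcal O(D_i)=\mathbf e(l_i)e^{D_i}$. For convergence see [BH, §3].

The orbifold Chern character lets us regard $B(a)$ as an element of $K^0(\mathbb P)\otimes\mathbb C$. The *central charge* of $E\in K^0(Y)$ is
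$$Z_a(E)=\chi\big(Y,E\otimes\iota^*B(a)\big).$$
If $Y$ is a manifold, this is Hosono's expression $\int_Y\operatorname{ch}(E)B(a)\operatorname{Td}_Y$.

All K-groups are topological and $\mathbb Z/2$-graded. For $\gamma\in K_n(\check Y_a)$, let $[\gamma]\in H_n(\check Y_a,\mathbb Q)$ be the degree $n$ part of its Chern character on the coarse space.

### 1.2 Results

**Theorem A.** *There is a class in $K^n(Y\times\check Y_a)$ whose slant product is an isomorphism*
$$\Psi_a:K_*(\check Y_a)\xrightarrow{\ \sim\ }K^{n-*}(Y).$$
*In particular, if $\check Y_a$ is a manifold, then $K^*(Y)\cong K^{*+n}(\check Y_a)$, torsion included.*

**Theorem B.** *The isomorphism $\Psi_a$ is locally constant in $\log a$ and has the following properties. The signs are independent of $a,\gamma,\gamma'$.*

1. *Monodromy along $\log a\mapsto\log a+2\pi\mathrm ik$, $k\in\mathbb Z^{\bar I}$, corresponds to tensoring with $\mathcal O(\sum k_iD_i)$.*
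2. *For every $\gamma\in K_n(\check Y_a)$,*
$$\int_{[\gamma]}\Omega_a=\pm(2\pi\mathrm i)^nZ_a(\Psi_a\gamma).$$
3. *If a nonzero multiple of $\Psi_a\gamma$ is restricted from $\mathbb P$, then for every $\gamma'\in K_n(\check Y_a)$,*
$$[\gamma]\cdot[\gamma']=\pm\chi\big(Y,(\Psi_a\gamma)^\vee\otimes\Psi_a\gamma'\big).$$

**Corollary C (Hosono's conjecture).** *Let $n=3$, and suppose $Y$ and $\check Y_a$ are connected manifolds. (They are manifolds whenever both subdivisions are maximal.) Then*
$$\Big\{(2\pi\mathrm i)^{-3}\textstyle\int_\gamma\Omega_a:\gamma\in H_3(\check Y_a,\mathbb Z)\Big\}=\{Z_a(E):E\in K^0(Y)\}$$
*as groups of functions of $\log a$.*

*If $b_1(\check Y_a)=0$, there is an isomorphism*
$$\operatorname{mir}:K^0(Y)/\mathrm{tors}\to H_3(\check Y_a,\mathbb Z)/\mathrm{tors},\qquad \int_{\operatorname{mir}E}\Omega_a=(2\pi\mathrm i)^3Z_a(E).$$
*If moreover toric divisors span $H^2(Y,\mathbb Q)$, then $\operatorname{mir}$ carries the Euler form to the intersection form, up to one overall sign.*

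The last case is the setting of [Ho, Conjecture 2.2], where the series has one variable for each Kähler parameter. In that case $K^0(Y)/\mathrm{tors}$ is the numerical Grothendieck group, by the integral Hodge conjecture proved in [Vo].

**Corollary D (hyperplane conjecture for complete intersections).** *For all $n$ and $r$, the periods of $\Omega_a$ over $H_n(\check Y_a,\mathbb C)$ are exactly the linear combinations of the components of $L_1\cdots L_r\cup B(a)$.*

We do not claim Theorem B(3) when neither class is rationally restricted from $\mathbb P$.

### 1.3 Previous results

*K-theory.* Theorem A is the Batyrev–Borisov case of a folklore conjecture. Treumann [Tr, §§1, 3.1] formulates the conjecture, describes it as open, and proves it for some flat threefolds. The equality of ranks follows from [BB2]. Batyrev and Kreuzer [BK] matched the torsion in cohomology for hypersurfaces in toric fourfolds, using the computer classification of reflexive polytopes; see also [DM]. Matessi and Renaudineau [MR] proved an analogue in tropical homology for hypersurfaces with unimodular triangulations.

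*Periods.* Lee [Le] proved the hyperplane conjecture of [HLY] for hypersurfaces, after Lian and Zhu [LZ] had treated projective space. This is an equality of complex vector spaces. Lee leaves complete intersections and integral structures open.

Iritani [Ir] realized as integral periods the central charges of classes restricted from $\mathbb P$ and, for hypersurfaces, of a point. For hypersurfaces he also matched the ambient lattice with the lattice of vanishing cycles. These lattices are proper in general: for the quintic, the restricted classes have index $25$ in $K^0(Y)$.

Tropical computations of particular periods appear in [AGIS, Ya], and Han [Ha] treats the noncompact toric version of Hosono's conjecture. Homological mirror symmetry gives Hodge-theoretic mirror symmetry for a large class of hypersurfaces [GHHPS, GS].

What is new here is an isomorphism of the *entire* integral groups, with the period formula for every class, in all dimensions and codimensions.

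### 1.4 Method

Treumann proposed to prove the conjecture with a Poincaré bundle on the fibre product of dual torus fibrations, and identified the singular fibres as the main obstacle [Tr, §3.3]. We avoid them by passing to Landau–Ginzburg models and replacing each by a skeleton whose fibres are compact abelian group stacks.

The skeleton combines moment-angle complexes [BP] with the skeleta of [FLTZ, RSTZ]. Both skeleta are stratified by orthogonal pairs of cones, an indexing also used in [HL, MR]. The Poincaré kernel is triangular for these stratifications, and each diagonal entry is an elementary T-duality.

## 2. Conventions and Landau–Ginzburg models

Let a compact abelian Lie group $G$ act with finite stabilizers on a locally compact space $S$. Suppressing the group, put
$$K_c^*(S)=K_*(C_0(S)\rtimes G),\qquad K^{\rm lf}_*(S)=KK_*(C_0(S)\rtimes G,\mathbb C).$$
The first is equivariant K-theory with compact supports. Both depend only on the quotient stack, and both have long exact sequences for closed invariant subsets. On compact pairs they define equivariant theories $K^*,K_*$, which extend to $G$-CW pairs. For free actions these are the usual theories of the quotient.

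A class in $K_c^m(S\times S')$ gives a slant product $K_*^{\rm lf}(S')\to K_c^{m-*}(S)$ by the Kasparov product. The averaging projection gives a map $C_0(S/G)\to C_0(S)\rtimes G$, and hence a pushforward in K-homology to the coarse space.

"Equivalence" means equivariant homotopy equivalence. Our spaces are semialgebraic or open in $G$-manifolds, so it suffices to check weak equivalence on fixed loci. We identify a simplicial cone with its set of rays.

Put $N=\bar N\oplus\mathbb Z^r$, with dual lattice $M$ and rank $m=n+2r$. Let $I=\bar I\sqcup\{1,\dots,r\}$; the letter $q$ always denotes one of the last $r$ indices. Set
$$v_i=(\bar v_i,e_q)\ \ (i\in I_q),\qquad v_q=(0,e_q),\qquad \delta=\sum_qv_q,\qquad D_q=-L_q,\qquad\psi_q=0.$$
Adjoining all the $v_q$ to the maximal cones of $\bar\Sigma$ gives the fan $\Sigma$ of $X=\operatorname{Tot}(\bigoplus L_q^{-1})$. Its support is a cone $C\subset N_{\mathbb R}$. On the mirror side we obtain $\check\Sigma$, $(u_j)_{j\in J}$, $\check\delta$, $\check\psi$, $\check X$ and $\check C\subset M_{\mathbb R}$.

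The cones $C$ and $\check C$ are dual [BB1], and $\langle\delta,u_j\rangle=\langle v_i,\check\delta\rangle=1$. After scaling $\check\psi$, projectivity gives for each $\tau\in\check\Sigma$ a vector $\nu_\tau\in N_{\mathbb R}$ with
$$\langle\nu_\tau,u_j\rangle=\check\psi_j\ \ (j\in\tau),\qquad\langle\nu_\tau,u_j\rangle\le\check\psi_j-1\ \ (j\notin\tau).\tag{2.1}$$
The same holds for $\Sigma$ and $\psi$. A point $s\in\check C$ has unique coordinates $s_j\ge0$, supported on a cone of $\check\Sigma$, with $s=\sum s_ju_j$. Put $|s|=\sum s_j$, and use the same notation for $t\in C$.

Let $T_N=N_{\mathbb R}/N$ and $G=\ker(U(1)^I\to T_N)$. Then $X=[U/G_{\mathbb C}]$, where
$$U=\{x\in\mathbb C^I:\{i:x_i=0\}\in\Sigma\}.$$
Write $x^u=\prod x_i^{\langle v_i,u\rangle}$, and $\mathcal O(k)=\mathcal O(\sum_Ik_iD_i)$ for $k\in\mathbb Z^I$. Fix a linear section of $\mathbb R^I\to N_{\mathbb R}$. It lets $\nu\in N_{\mathbb C}$ act on $U$ with $(e^\nu x)^u=e^{\langle\nu,u\rangle}x^u$.

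For $\beta\in\mathbb R^J$ and $\alpha\in\mathbb R^I$ define functions on $X$ and $\check X$ by
$$f=\sum_jw_j,\quad w_j=e^{-R\check\psi_j}\mathbf e(\beta_j)x^{u_j};\qquad g_\alpha=\sum_ia_iy^{v_i},\quad a_i=e^{-R\psi_i}\mathbf e(\alpha_i).$$
The function $f$ is linear on fibres: $f=\sum x_qF_q$, with $F_q$ a section of $L_q$. We show in §3 that the $F_q$ are transverse. All transverse complete intersections are isotopic in $\mathbb P$, so we take $Y=\{F_1=\dots=F_r=0\}$ with $\beta=0$. Similarly $g_\alpha$ defines $\check Y_\alpha=\{W_q+a_q=0\ \forall q\}$. The family of §1 has $\alpha_q=-\frac12$.

The projection $\{\operatorname{Re}f>0\}\to\mathbb P\setminus Y$ is a bundle of half-spaces. It has the section $x_q=\bar F_q$, defined using Hermitian metrics. The Thom isomorphism therefore gives
$$K^*(X,\operatorname{Re}f>0)=K^*(\mathbb P,\mathbb P\setminus Y)=K^*(Y),\qquad K_*(\check X,\operatorname{Re}g_\alpha>0)=K_*(\check Y_\alpha).\tag{2.2}$$
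The forgetful map from the first group to $K^*(X)=K^*(\mathbb P)$ is $\iota_*$.

Finally, $K^0(\mathbb P)$ is generated by ample line bundles. Indeed, the Białynicki-Birula cells have the form $[\mathbb C^k/H]$ with $H\subset G$ finite, and their closures are intersections of toric divisors. The Gysin sequences then show that the $\mathcal O(k)$ generate. If $\mathcal A$ is ample on the coarse space, then $1-\mathcal A$ is nilpotent. So $\mathcal A^{-1}$ is a polynomial in $\mathcal A$, and the ample $\mathcal O(k)$ suffice.

## 3. The skeleton

Let $\mathbb D$ be the closed unit disc. The moment-angle complex
$$\mathcal Z=\{x\in\mathbb D^I:\{i:|x_i|<1\}\in\Sigma\}$$
is an equivariant deformation retract of $U$. This holds for any simplicial complex [BP, Theorem 4.7.5]. Define
$$\mathbb X=\{(x,s)\in\mathcal Z\times\check C:\ s_j>0\Rightarrow\mathbf e(\beta_j)x^{u_j}=1\}.$$
Let $\mathbb X_{\le1}$ and $\mathbb F$ be the subsets where $|s|\le1$ and $|s|=1$.

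Define $\nu(s)$ for $|s|=1$ by sending the barycentre of $\tau$ to $\nu_\tau$ and extending affinely over the barycentric subdivision. By (2.1), the number $\langle\nu(s),u_j\rangle-\check\psi_j$ is always $\le0$. It equals $0$ if $s_j$ is a largest coordinate of $s$, and it is $\le-1$ if $s_j=0$. Put
$$\rho:\mathbb X\to U,\qquad\rho(x,s)=\exp\big(R\min(1,|s|)\,\nu(s/|s|)+|s|\delta\big)x.$$
Write $\mu=\max_j|w_j|$. At a point $\rho(x,s)$ with $|s|\ge1$ we have
$$\mu=e^{|s|},\qquad w_j>0\ \text{ if }s_j>0,\qquad|w_j|\le e^{-R}\mu\ \text{ if }s_j=0.\tag{3.1}$$
For large $R$, therefore, $\operatorname{Re}f>2$ at such points.

**Proposition 3.1.** *For $R\gg0$ and all $\beta$, the sections $F_q$ are transverse, and $\rho:(\mathbb X_{\le1},\mathbb F)\to(U,\operatorname{Re}f>0)$ is an equivalence of pairs.*

*Proof.* Fix a small $\epsilon>0$ and take $e^{-R}<\epsilon^{|J|}$. Implied constants below do not depend on $\epsilon$, $R$ or $\beta$.

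**Step 1: where $\mu>0$, the set $S=\{j:|w_j|\ge\epsilon\mu\}$ is a cone of $\check\Sigma$.** Write $\sum_{j\in S}u_j=\sum_{k\in\tau}c_ku_k$ with $\tau\in\check\Sigma$ and $c_k\ge0$. Then $\sum c_k=|S|$. If $S\not\subset\tau$, pairing with $\nu_\tau$ gives $\sum c_k\check\psi_k\le\sum_S\check\psi_j-1$. Hence
$$\prod_{j\in S}|w_j|\le e^{-R}\prod_k|w_k|^{c_k}\le e^{-R}\mu^{|S|},$$
a contradiction.

**Step 2: a flow.** By Step 1, the open sets
$$\{w_j\ne0\text{ for }j\in\tau,\ \ |w_j|<\epsilon\mu\text{ for }j\notin\tau\},\qquad\tau\in\check\Sigma,$$
cover $\{\mu>0\}$. On each of them, solve $\langle\xi,u_j\rangle=|w_j|/w_j$ $(j\in\tau)$ for $\xi\in N_{\mathbb C}$, using a fixed linear right inverse. Patch with an invariant partition of unity. The resulting function $\xi$ is uniformly bounded, so it generates a complete equivariant flow on $\{\mu>0\}$.

Along the flow, $\dot w_j=|w_j|$ if $|w_j|\ge\epsilon\mu$, and $\dot w_j=O(\epsilon\mu)$ otherwise. In particular $\dot f=\sum|w_j|+O(\epsilon\mu)\ne0$. Each $L_q$ is generated by its vertex monomials, so $\mu>0$ off the zero section of $X$. Thus $f$ has no critical point off the zero section, which means that the $F_q$ are transverse.

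The function $\varphi=\operatorname{Re}f/\sum|w_j|$ satisfies
$$\dot\varphi=1-\varphi^2+O(\epsilon).$$
Put $c=1/(2|J|)$, $V_j=\{\operatorname{Re}w_j>c\mu\}$ and $V=\bigcup V_j$. The function $\zeta=\max_j\operatorname{Re}w_j/\mu$ is Lipschitz along trajectories. It satisfies $\dot\zeta\ge\zeta-\zeta^2\ge0$ almost everywhere where $\zeta\ge\epsilon$. So $V=\{\zeta>c\}$ is forward invariant. Moreover
$$\{\varphi>\tfrac12\}\subset V\subset\{\varphi>-1+|J|^{-2}\}.$$

We use the following principle. Suppose $O\subset O'$ are forward invariant open sets and every point of $O'$ eventually enters $O$. Then the inclusion is an equivalence, because every compact subset of $O'$ flows into $O$.

For small $\epsilon$, the principle shows that $\{\varphi>\frac12\}$ includes by an equivalence into both $V$ and $\{\operatorname{Re}f>0\}$. By (3.1), $\rho(\mathbb F)\subset\{\varphi>\frac12\}$. Also $\mathbb X_{\le1}\simeq\mathcal Z\simeq U$. It remains to show that $\rho:\mathbb F\to V$ is an equivalence.

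**Step 3: comparison of covers.** For small $\epsilon'>0$, the open sets
$$\mathbb F_j=\{s_j>(1-\epsilon')\max_ks_k\}$$
cover $\mathbb F$ and satisfy $\rho(\mathbb F_j)\subset V_j$. It suffices to compare the finite intersections $\mathbb F_\tau$ and $V_\tau$. Both are empty unless $\tau\in\check\Sigma$. For $\tau\in\check\Sigma$ put
$$\mathcal Z^\tau=\{x\in\mathcal Z:\mathbf e(\beta_j)x^{u_j}=1\ \forall j\in\tau\},\qquad V'_\tau=\{x\in U:\operatorname{Re}w_j>0\ \forall j\in\tau\}.$$
Moving $s$ linearly to the barycentre of $\tau$ retracts $\mathbb F_\tau$ onto a copy of $\mathcal Z^\tau$. On that copy, $\rho$ is homotopic in $V'_\tau$ to the inclusion. So it suffices to prove that $\mathcal Z^\tau\subset V_\tau'$ and $V_\tau\subset V'_\tau$ are equivalences.

Let $I^\tau=\{i:v_i\perp\tau\}$. The conditions on $w_j$ $(j\in\tau)$ involve exactly the coordinates outside $I^\tau$. Thus $V_\tau'$ is a product of two factors:

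- the space $U$ for the subcomplex of $\Sigma$ induced on $I^\tau$;
- the set $\{x\in(\mathbb C^*)^{I\setminus I^\tau}:\operatorname{Re}w_j>0\ \forall j\in\tau\}$.

The $u_j$ $(j\in\tau)$ are independent. Hence the second factor is an equivariantly trivial bundle over the convex space with coordinates $\log|x_i|$ and $\arg w_j\in(-\frac\pi2,\frac\pi2)$. The space $\mathcal Z^\tau$ is the product of the moment-angle complex of the first factor with the fibre over the origin. This proves the first equivalence.

Now flow by $-\sum_{i\in I^\tau}v_i$. This fixes $w_k$ when $u_k\perp I^\tau$, and contracts the other $w_k$ to zero. By the principle of Step 2, $V_\tau$ is equivalent to
$$\{\operatorname{Re}w_j>c|w_k|\text{ for all }j\in\tau\text{ and all }u_k\perp I^\tau\}.$$
This is the preimage of a nonempty convex subset of the convex space above, because $\log|w_j|+\log\cos\arg w_j$ is concave. The second equivalence follows. ∎

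From now on $\beta=0$. The mirror skeleton is
$$\check{\mathbb X}_\alpha=\{(y,t)\in\check{\mathcal Z}\times C:\ t_i>0\Rightarrow\mathbf e(\alpha_i)y^{v_i}=1\},$$
with its map $\check\rho$. The ends of both skeleta are products with a half-line. So Proposition 3.1 and (2.2) give
$$K_c^*(\mathbb X)=K^*(Y),\qquad K_*^{\rm lf}(\check{\mathbb X}_\alpha)=K_*(\check Y_\alpha).\tag{3.2}$$
Likewise $K_c^m(\mathbb X\times\check{\mathbb X}_\alpha)=K^n(Y\times\check Y_\alpha)$.

## 4. T-duality

### 4.1 The common base

Identify $M_{\mathbb R}$ with $N_{\mathbb R}$ by an inner product. Nearest-point projection onto $C$ shows that
$$\mathbb B=\{(t,s)\in C\times\check C:\langle t,s\rangle=0\}\longrightarrow N_{\mathbb R},\qquad(t,s)\mapsto t-s,$$
is a homeomorphism. Put $b_i=1-|x_i|$ and $\check b_j=1-|y_j|$. If $s_j>0$ on $\mathbb X$, then $b_i=0$ whenever $\langle v_i,u_j\rangle>0$. Hence both skeleta map to $\mathbb B$, by $(\sum b_iv_i,s)$ and $(t,\sum\check b_ju_j)$.

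Their difference is
$$\Phi:\mathbb X\times\check{\mathbb X}_\alpha\to N_{\mathbb R},\qquad\Phi=\Big(\sum b_iv_i-s\Big)-\Big(t-\sum\check b_ju_j\Big).$$
The zero set of $\Phi$ is the fibre product $\{t_i=b_i,\ s_j=\check b_j\ \forall i,j\}$. It is compact and lies in the open set
$$\mathcal W=\{x_i=0\Rightarrow t_i>0,\quad y_j=0\Rightarrow s_j>0\}.$$

### 4.2 The kernel

The Poincaré bundle on $T_N\times T_M$ is the quotient of $N_{\mathbb R}\times T_M\times\mathbb C$ by
$$(\xi,\eta,z)\sim(\xi+v,\eta,\mathbf e(-\langle v,\eta\rangle)z),\qquad v\in N.$$
Where $\langle v_i,\eta\rangle+\alpha_i\in\mathbb Z$, translation along $v_i$ lifts to the circle action
$$c\cdot(\xi,\eta,z)=(\xi+cv_i,\eta,\mathbf e(c\alpha_i)z),\qquad c\in\mathbb R/\mathbb Z.\tag{4.1}$$
Where $\langle\xi,u_j\rangle\in\mathbb Z$, translation along $u_j$ lifts to
$$c\cdot(\xi,\eta,z)=(\xi,\eta+cu_j,\mathbf e(-c\langle\xi,u_j\rangle)z).\tag{4.2}$$
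Actions of the same type commute. The actions (4.1) and (4.2) commute when $\langle v_i,u_j\rangle=0$.

At a point of $\mathcal W$, let $\sigma=\{i:x_i=0\}$ and $\tau=\{j:y_j=0\}$. Then $\sigma\perp\tau$. A choice of phases for all coordinates determines a point of $T_N\times T_M$, and hence a line. The choices form a torsor under $U(1)^\sigma\times U(1)^\tau$. Since $t_i>0$ on $\sigma$ and $s_j>0$ on $\tau$, formulas (4.1) and (4.2) identify all these lines.

The resulting lines form a $G\times\check G$-equivariant line bundle $\mathcal P_\alpha$ on $\mathcal W$. Indeed, the conditions $t_i>0$ and $s_j>0$ persist in a neighbourhood. On that neighbourhood, $\mathcal P_\alpha$ is pulled back from the line bundle obtained by descent to $T_{\sigma,\tau}\times\check T_{\sigma,\tau}$, where
$$T_{\sigma,\tau}=\{x\in U(1)^{I\setminus\sigma}:x^{u_j}=1\ \forall j\in\tau\},$$
$$\check T_{\sigma,\tau}=\{y\in U(1)^{J\setminus\tau}:\mathbf e(\alpha_i)y^{v_i}=1\ \forall i\in\sigma\}.$$

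Replacing $\alpha$ by $\alpha+k$, with $k\in\mathbb Z^I$, leaves the spaces unchanged and multiplies (4.1) by $\mathbf e(ck_i)$. Multiplying $z$ by $\prod(\text{phase of }x_i)^{-k_i}$ undoes this. Therefore
$$\mathcal P_{\alpha+k}=\mathcal P_\alpha\otimes\mathcal O(-k).\tag{4.3}$$

Let $\vartheta\in K^m(N_{\mathbb R},N_{\mathbb R}\setminus0)$ be the Bott class. By excision we can define
$$\kappa_\alpha=\mathcal P_\alpha\cdot\Phi^*\vartheta\ \in\ K_c^m(\mathbb X\times\check{\mathbb X}_\alpha).$$
Let $\Psi_\alpha$ be the slant product with $\kappa_\alpha$.

### 4.3 Invertibility

Let $\Pi$ be the set of pairs $p=(\sigma,\tau)\in\Sigma\times\check\Sigma$ with $\sigma\perp\tau$. Order it by $p\le p'$ if $\sigma\subset\sigma'$ and $\tau\supset\tau'$. Define strata
$$\mathbb X_p=\big\{\{i:x_i=0\}=\sigma,\ \operatorname{supp}s=\tau\big\},$$
$$\check{\mathbb X}_p=\big\{\operatorname{supp}t=\sigma,\ \{j:y_j=0\}=\tau\big\}.$$
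For $Q\subset\Pi$, write $\mathbb X_Q$ and $\check{\mathbb X}_Q$ for the corresponding unions. Lower sets give open subsets of $\mathbb X$ and closed subsets of $\check{\mathbb X}_\alpha$. The triangularity of the kernel is the identity
$$\mathcal W=\bigcup_{p\le p'}\mathbb X_p\times\check{\mathbb X}_{p'}.\tag{4.4}$$

Call $Q$ *convex* if it is the intersection of an upper set $Q^+$ and a lower set $Q^-$. By (4.4), $\Phi^{-1}(0)$ then has the same intersection with $\mathbb X_Q\times\check{\mathbb X}_Q$ as with the closed set $\mathbb X_{Q^+}\times\check{\mathbb X}_{Q^-}$. This intersection is compact. So the formula for $\kappa_\alpha$ defines a class $\kappa_Q\in K_c^m(\mathbb X_Q\times\check{\mathbb X}_Q)$ and a map
$$\Psi_Q:K^{\rm lf}_*(\check{\mathbb X}_Q)\to K_c^{m-*}(\mathbb X_Q).$$

These maps are flat in $\alpha$. To see this, let $\mathsf A\subset\mathbb R^I$ be a convex polytope. The family of strata $\check{\mathbb X}_p$ over $\mathsf A$ is trivialized by torus translations, because the $v_i$ $(i\in\sigma)$ are independent. By the five lemma, each fibre $\check{\mathbb X}_Q$ includes into the total family by an isomorphism on $K^{\rm lf}_*$. The kernel is defined on the total family.

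If $\mathsf A$ is small, $\check\rho$ maps the locus $|t|=1$ of the whole family into $\{\operatorname{Re}g_\alpha>1\}$ for every $\alpha\in\mathsf A$. Hence this flat structure agrees, under (3.2), with parallel transport on $K_*(\check Y_\alpha)$.

**Theorem 4.1.** *The map $\Psi_Q$ is an isomorphism for every convex $Q$. These maps commute with restriction to upper subsets.*

*Proof.* By flatness we may assume $\alpha=0$.

**Reduction to one stratum.** Let $Q'$ be a lower subset of $Q$, with complement $Q''$. Consider
$$\begin{array}{ccccccc}
K^{\rm lf}_*(\check{\mathbb X}_{Q'})&\to&K^{\rm lf}_*(\check{\mathbb X}_Q)&\to&K^{\rm lf}_*(\check{\mathbb X}_{Q''})&\to&K^{\rm lf}_{*-1}(\check{\mathbb X}_{Q'})\\
\downarrow&&\downarrow&&\downarrow&&\downarrow\\
K_c^{m-*}(\mathbb X_{Q'})&\to&K_c^{m-*}(\mathbb X_Q)&\to&K_c^{m-*}(\mathbb X_{Q''})&\to&K_c^{m-*+1}(\mathbb X_{Q'}).
\end{array}$$
By (4.4), $\kappa_Q$ comes from a compactly supported class on the open set
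$$O=(\mathbb X_Q\times\check{\mathbb X}_Q)\setminus(\mathbb X_{Q''}\times\check{\mathbb X}_{Q'}).$$
This class restricts to $\kappa_{Q'}$ and $\kappa_{Q''}$ on the disjoint closed subsets $\mathbb X_{Q'}\times\check{\mathbb X}_{Q'}$ and $\mathbb X_{Q''}\times\check{\mathbb X}_{Q''}$ of $O$. So the first two squares commute.

The complement of these two subsets in $O$ is $\mathbb X_{Q'}\times\check{\mathbb X}_{Q''}$. The coboundaries of $\kappa_{Q'}$ and $\kappa_{Q''}$ in its K-theory therefore sum to zero. So the third square commutes up to sign. By the five lemma and induction, it suffices to treat $Q=\{p\}$.

**The base directions.** For $p=(\sigma,\tau)$, separating absolute values from phases gives
$$\mathbb X_p=S_p\times T_p,\qquad\check{\mathbb X}_p=\check S_p\times\check T_p.$$
Let $\theta=C\cap\tau^\perp$ and $\check\theta=\check C\cap\sigma^\perp$. The coordinates $b_i\in[0,1)$, $i\notin\sigma$, range over the open cone on the link of $\sigma$ in the triangulation of $\theta$. Consequently
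$$S_p\cong\frac{\theta+\mathbb R\sigma}{\mathbb R\sigma}\times\operatorname{relint}\tau,\qquad\check S_p\cong\operatorname{relint}\sigma\times\frac{\check\theta+\mathbb R\tau}{\mathbb R\tau}.$$
By duality of faces, $\sigma$ meets $\operatorname{relint}\theta$ if and only if $\tau$ meets $\operatorname{relint}\check\theta$. If this fails, neither quotient cone is a linear space. Then $S_p$ and $\check S_p$ are homeomorphic to closed half-spaces, and both K-groups vanish.

Otherwise $\theta$ and $\check\theta$ are dual faces, and $S_p,\check S_p$ are Euclidean spaces of total dimension $m$. On $S_p\times\check S_p$ we have
$$\Phi=\Big(\sum_{i\notin\sigma}b_iv_i+\sum_{i\in\sigma}(1-t_i)v_i\Big)+\Big(\sum_{j\notin\tau}\check b_ju_j+\sum_{j\in\tau}(1-s_j)u_j\Big).$$
This map has exactly one zero. Near that zero it is a local homeomorphism to $\mathbb R\theta\oplus\mathbb R\check\theta=N_{\mathbb R}$. Hence $\Phi^*\vartheta$ generates $K_c^m(S_p\times\check S_p)$. It remains to show that the slant product with $\mathcal P_0$ is an isomorphism $K_*(T')\to K^{-*}(T)$, where $T=[T_p/G]$ and $T'=[\check T_p/\check G]$.

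**The torus directions.** We have
$$T=\big[\{\xi\in T_N:\langle\xi,u_j\rangle\in\mathbb Z\ \forall j\in\tau\}\big/U(1)^\sigma\big],$$
and similarly for $T'$. Choose a splitting $N=N_1\oplus N_2\oplus N_3$ with $N_1=N\cap\mathbb R\sigma$ and $N_1\oplus N_2=N\cap\tau^\perp$. Let $M=M_1\oplus M_2\oplus M_3$ be the dual splitting. The groups $H=N_1/\mathbb Z\sigma$ and $H'=M_3/\mathbb Z\tau$ are finite. With hats denoting character groups,
$$T=BH\times T_{N_2}\times\widehat{H'},\qquad T'=\widehat H\times T_{M_2}\times BH'.$$
By (4.1) and (4.2), $\mathcal P_0$ is the external product of the Poincaré bundle on $T_{N_2}\times T_{M_2}$ and the duals of the tautological bundles on $BH\times\widehat H$ and $\widehat{H'}\times BH'$.

The last two factors give isomorphisms, because the characters of a finite abelian group form a basis of its representation ring. The Poincaré bundle is a product of bundles on $S^1\times S^1$. Each has class $1\otimes1\pm\varepsilon\otimes\varepsilon$, where $\varepsilon$ generates $K^1(S^1)$, and so gives an isomorphism. All these K-groups are free, so the Künneth formula completes the proof. ∎

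Taking $Q=\Pi$ and using (3.2) proves **Theorem A**. Flatness and (4.3) prove **Theorem B(1)**. We extend $\Psi$ to nearby values of $|a|$ by parallel transport.

## 5. Periods

Let $Q$ be the upper set $\{\tau=0\}$. Then $\mathbb X_Q=\mathcal Z$. The space $\check{\mathbb X}_Q$ is the open set $\check{\mathbb X}^*_\alpha$ where all $y_j\ne0$, and $\check G$ acts freely on it. Theorem 4.1 gives an isomorphism
$$\Psi^\circ_\alpha:K^{\rm lf}_m(\check{\mathbb X}^*_\alpha)\xrightarrow{\sim}K^0(\mathbb P),\qquad\Psi_\alpha^\circ(\gamma|_{\check{\mathbb X}^*_\alpha})=\iota_*\Psi_\alpha(\gamma).\tag{5.1}$$
We show that periods factor through this group, and then compute them on generators.

### 5.1 Exponential periods

Let $p_q$ be the fibre coordinates of $\check X$ over the torus of $\check{\mathbb P}$. Then $g_\alpha=\sum p_q(W_q+a_q)$. The form $\omega=\bigwedge d\log z_k\wedge\bigwedge dp_q$ extends to a holomorphic volume form on $\check X$. Let $\partial$ be the toric boundary. Define
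$$\operatorname{Per}:H_m(\check X,\ \partial\cup\{\operatorname{Re}g_\alpha\ge1\};\ \mathbb Q)\to\mathbb C$$
as follows. Extend a relative cycle to infinity by scaling the part of its boundary in $\{\operatorname{Re}g_\alpha\ge1\}$ along the fibres. Then integrate $e^{-g_\alpha}\omega$. This is well defined by Stokes' theorem, since $\omega$ restricts to zero on $\partial$.

Composing with $\check\rho_*$ and the degree $m$ Chern character defines $\operatorname{Per}$ on $K^{\rm lf}_m(\check{\mathbb X}^*_\alpha)$. Locally in $\alpha$, a flat family is represented by a fixed chain. Its period is therefore real analytic in $\alpha$.

**Lemma 5.1.** *For $\gamma\in K_n(\check Y_\alpha)$, we have*
$$\operatorname{Per}(\gamma|_{\check{\mathbb X}^*_\alpha})=\pm(2\pi\mathrm i)^r\int_{[\gamma]}\Omega,$$
*where $\Omega$ is the residue form for the equations $W_q+a_q$.*

*Proof.* The Thom isomorphisms in K-homology and in homology differ by a polynomial in the classes $c_1(\check L_q)$ with constant term $\pm1$. These classes annihilate $\Omega$ by Hodge type. So we may use the homological Thom image of $[\gamma]$.

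Put $g_q=W_q+a_q$. For every small $\hbar>0$, the Thom image is represented by the graph $p_q=\bar g_q/\hbar$ over a normal disc bundle of $[\gamma]$. On this graph, $g_\alpha=\sum|g_q|^2/\hbar$. The period is independent of $\hbar$. As $\hbar\to0$ it concentrates on $[\gamma]$, and each normal direction contributes
$$\int_{\mathbb C}e^{-|w|^2/\hbar}\,\frac{dw\wedge d\bar w}{\hbar}=-2\pi\mathrm i.\qquad∎$$

### 5.2 The positive locus

Let $\Theta=\{(y,t)\in\check{\mathbb X}^*_0:y_j>0\ \forall j\}$. Setting $s=-\sum(\log y_j)u_j$ identifies $\Theta$ with $\mathbb B\cong\mathbb R^m$. It is closed in $\check{\mathbb X}_0^*/\check G$, so it has a class in $K^{\rm lf}_m(\check{\mathbb X}^*_0)$. Let $\Theta(\alpha)$ be the flat continuation of this class.

**Lemma 5.2.** *For a suitable orientation, $\Psi^\circ_\alpha\Theta(\alpha+k)=\mathcal O(k)$ for all $k\in\mathbb Z^I$. Moreover, $\check\rho_*\Theta$ is $\pm$ the class of the positive real locus $M_{\mathbb R}\subset\check X$.*

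*Proof.* On $\mathcal Z\times\Theta$ we have $\eta=0$ and $\alpha=0$, so $\mathcal P_0$ is equivariantly trivial. The map $\Phi$ depends on $x$ only through $b=(b_i)$, which ranges over a compact contractible set. For fixed $b$, it is an open embedding of $\Theta$ whose image contains $0$. Thus the kernel is $\pm(1\times\text{Bott class})$, and we orient $\Theta$ so that $\Psi_0^\circ\Theta=1$. Flatness and (4.3) give the first claim.

In logarithmic coordinates, $\check\rho:\Theta\to M_{\mathbb R}$ has the form
$$(t,s)\mapsto|t|\check\delta-s+O(1).$$
The linear homotopy from this map to the homeomorphism $t-s$ is proper. Indeed, since $\langle t,s\rangle=0$, its pairing with $t$ is at least $c|t|^2-O(|t|)$ for some $c>0$. So a bound on its value bounds first $t$ and then $s$. Hence $\check\rho|_\Theta$ is proper of degree $\pm1$.

The class $\check\rho_*\Theta$ comes from the nonnegative locus of $\check X$. Its relative homology in degree $m$ is the Borel–Moore homology of the convex open set $\{g_0<2\}\subset M_{\mathbb R}$, which is $\mathbb Z$. The class is therefore determined by the degree. ∎

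### 5.3 The integral over the positive locus

Extend (1.1) to general $a_q$ by multiplying its $l$-th term by $\prod_q(e^{\pi\mathrm i}a_q)^{-1-d_q-\hat L_q}$. Denote the result by $B_\alpha$. The extra factor is $1$ when all $\alpha_q=-\frac12$, and
$$B_{\alpha+k}=\mathcal O(k)\otimes B_\alpha.$$
For $\operatorname{Re}\lambda\in\operatorname{int}C$ and $\operatorname{Re}a_i>0$, put
$$\mathcal I(\lambda)=\int_{M_{\mathbb R}}\exp\Big(\langle\lambda,\eta\rangle-\sum_{i\in I}a_ie^{\langle v_i,\eta\rangle}\Big)d\eta.$$
The following evaluation is a case of Han's formula [Ha]; compare [Ir]. We include a proof.

**Lemma 5.3.** *For $R\gg0$ and $\alpha$ near $0$,*
$$\mathcal I(\delta)=(-1)^r(-2\pi\mathrm i)^d\chi(\mathbb P,B_\alpha).$$

*Proof.* Let $\sigma$ be a maximal cone of $\Sigma$. Let $l\in\mathbb C^I$ satisfy $\sum l_iv_i=-\lambda$, with $l_i\in\mathbb Z_{\ge0}$ for $i\notin\sigma$. Put
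$$A_{\sigma,l}=\frac1{[N:\mathbb Z\sigma]}\prod_{i\in\sigma}\Gamma(-l_i)a_i^{l_i}\prod_{i\notin\sigma}\frac{(-a_i)^{l_i}}{l_i!}.$$
We use the standard theorem on $\Gamma$-series [GKZ; SST, §§3.4–3.5]. For $R\gg0$, the sums of these terms over cosets of the relation lattice of the $v_i$ converge absolutely, and locally uniformly in $\lambda$ away from the poles. For very general $\lambda$, they form a basis of solutions of the GKZ system with parameter $-\lambda$.

Since $\mathcal I(\lambda)$ solves that system, we have $\mathcal I(\lambda)=\sum c_{\sigma,l}A_{\sigma,l}$, with coefficients constant on cosets. We claim that every coefficient is $1$.

The operator $-\partial/\partial a_i$ sends $\mathcal I(\lambda)$ to $\mathcal I(\lambda+v_i)$, and lowers $l_i$ by one in $A_{\sigma,l}$. To compute a given coefficient, we may therefore assume $l_i=0$ off $\sigma$ and $\operatorname{Re}l_i<0$ on $\sigma$. Translating $\eta$, we may also assume $\psi_i=0$ on $\sigma$ and $\psi_i>0$ off $\sigma$. As $R\to\infty$, dominated convergence gives $\mathcal I(\lambda)\to A_{\sigma,l}$.

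Consider any other term $(\sigma',l')$, and let $\psi_{\sigma'}$ be the linear function agreeing with $\psi$ on $\sigma'$. Strict convexity and $\operatorname{Re}\lambda\in\operatorname{int}\sigma$ give
$$\operatorname{Re}\sum_i\psi_il_i'=\sum_{i\notin\sigma'}\big(\psi_i-\psi_{\sigma'}(v_i)\big)l_i'-\psi_{\sigma'}(\operatorname{Re}\lambda)>0.$$
So all the other terms tend to $0$, and $c_{\sigma,l}=1$. Thus $\mathcal I(\lambda)=\sum A_{\sigma,l}$, and by continuity this holds wherever there are no poles.

Now apply
$$\Gamma(-x)=\frac{-2\pi\mathrm i\,e^{-\pi\mathrm ix}}{(1-\mathbf e(-x))\,\Gamma(1+x)}$$
to the $d$ indices in $\sigma\cap\bar I$. Using $\sum_Il_i=-\langle\lambda,\check\delta\rangle$, we obtain
$$A_{\sigma,l}=\frac{(-2\pi\mathrm i)^d\,e^{\pi\mathrm i\langle\lambda,\check\delta\rangle}}{[N:\mathbb Z\sigma]\prod_{i\in\sigma\cap\bar I}(1-\mathbf e(-l_i))}\ \prod_q\Gamma(-l_q)(e^{\pi\mathrm i}a_q)^{l_q}\prod_{i\in\bar I}\frac{a_i^{l_i}}{\Gamma(1+l_i)}.\tag{5.2}$$

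Take $\lambda=\delta-z\nu$ with $\nu\in N_{\mathbb R}$ generic. Write $\nu=\sum_{i\in\sigma}\nu_i^\sigma v_i$, with $\nu_i^\sigma=0$ off $\sigma$. Then $l=l^0+z\nu^\sigma$, where $l^0$ is an index of (1.1) extended by $l_q^0=-1-d_q$.

By Kawasaki's Riemann–Roch formula, the $l^0$-th term of $B_\alpha$ contributes to $\chi(\mathbb P,B_\alpha)$ its integral over $\mathbb P_{l^0}$ against
$$\prod_{i\in\bar I,\ l_i^0\in\mathbb Z}\frac{D_i}{1-e^{-D_i}}\ \prod_{i\in\bar I,\ l_i^0\notin\mathbb Z}\frac1{1-\mathbf e(-l_i^0)e^{-D_i}}.$$
Compute this integral by torus localization, with $\hat D_i|_\sigma=z\nu_i^\sigma$. The fixed point $\sigma$ contributes exactly (5.2) divided by $(-2\pi\mathrm i)^de^{\pi\mathrm i\langle\lambda,\check\delta\rangle}$. Fixed points with $l_i^0\in\mathbb Z_{<0}$ for some $i\notin\sigma$ contribute zero. The ordinary integral is the constant term in $z$.

Averaging over a small circle in $z$, on which the sum over $l^0$ converges uniformly, proves the lemma. ∎

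**Proof of Theorem B(2).** Lemmas 5.2 and 5.3 give
$$\operatorname{Per}\Theta(\alpha)=\pm(2\pi\mathrm i)^d\chi(\mathbb P,B_\alpha)$$
near $\alpha=0$. By analyticity this holds for all $\alpha$.

Given $\gamma$, write $\iota_*\Psi_\alpha\gamma=\sum n_k\mathcal O(k)$. By (5.1) and Lemma 5.2,
$$\gamma|_{\check{\mathbb X}_\alpha^*}=\sum n_k\Theta(\alpha+k).$$
Lemma 5.1 now yields
$$(2\pi\mathrm i)^r\int_{[\gamma]}\Omega=\pm(2\pi\mathrm i)^d\chi(\mathbb P,\iota_*\Psi_\alpha\gamma\otimes B_\alpha)=\pm(2\pi\mathrm i)^d\chi(Y,\Psi_\alpha\gamma\otimes\iota^*B_\alpha).$$
Set $\alpha_q=-\frac12$. Both sides are holomorphic in $\log a$, so the identity extends from $-R\psi+\mathrm i\mathbb R^{\bar I}$ to its neighbourhood. ∎

## 6. The intersection form

We first construct the cycle mirror to one line bundle. Suppose $\sum_I\alpha_iD_i$ is ample. For $\eta\in M_{\mathbb R}$ put $\ell_i=\langle v_i,\eta\rangle+\alpha_i$. Let $\Xi$ be the set of $(\eta,t)\in M_{\mathbb R}\times C$ satisfying
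$$\ell_i\ge0\ \text{ and }\ t_i\ell_i=0\quad(i\in\bar I),\qquad(\ell_q,t_q)\in\Upsilon\quad(1\le q\le r),$$
where
$$\Upsilon=([0,1]\times0)\cup(\{0,1\}\times\mathbb R_{\ge0})\cong\mathbb R.$$

For fixed $(\ell_q)$, the inequalities define the polytope of the ample class $\sum\alpha_iD_i+\sum\ell_qL_q$. All these polytopes have normal fan $\bar\Sigma$. Identifying them by barycentric subdivision gives $\Xi\cong\Xi_0\times\Upsilon^r$. Here $\Xi_0\cong\mathbb R^d$ is the union of the products of the faces of one such polytope with their normal cones.

Taking $|y_j|=1$ with phase $\eta$ gives a proper map $\Xi\to\check{\mathbb X}_\alpha/\check G$ into the free locus. The resulting classes form a flat family $\Xi(\alpha)\in K_m^{\rm lf}(\check{\mathbb X}_\alpha)$, which we continue to all $\alpha$. Put $L=\bigotimes L_q$.

**Lemma 6.1.** $\Psi_\alpha\Xi(\alpha)=\pm\iota^*L$.

*Proof.* On $\mathbb X\times\Xi$, deform $\Phi$ linearly to $\Phi-\delta/2$. The zero sets stay compact and inside $\mathcal W$. The final zero set lies in the open subset where $|x_q|<1$ for all $q$. There $s=0$, and this part of $\mathbb X$ is the product of the moment-angle complex of $\bar\Sigma$ with $r$ open discs.

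Let $\bar b$ and $\bar t$ be the projections of $\sum b_iv_i$ and $t$ to $\bar N_{\mathbb R}$. The coordinates $(\bar t,(t_q))$ on $C$ differ from linear coordinates by a piecewise linear shear, which is isotopic to the identity. So we may replace the map by
$$\big(\bar b-\bar t,\ (b_q-t_q-\tfrac12)_q\big).$$

On $T_N\times M_{\mathbb R}$, the coordinate $\mathbf e(\langle\xi,\eta\rangle)z$ trivializes the Poincaré bundle. In this trivialization the action (4.1) has weight $\ell_i$. For $i\in\bar I$ this weight is zero wherever $t_i>0$. Hence $\mathcal P_\alpha=\bigotimes\mathcal P_q$, where $\mathcal P_q$ is $U(1)$-equivariant and depends only on $(x_q,\ell_q,t_q)$. The slant product therefore factors.

The factor $\Xi_0$ contributes $\pm1$, because $\bar t:\Xi_0\to\bar N_{\mathbb R}$ is proper of degree $\pm1$.

The $q$-th factor $\Upsilon$ contributes a compactly supported $U(1)$-equivariant class on the open disc. By the Thom isomorphism, such a class is determined by its restriction to $x_q=0$. There the zeros are the two points $t_q=\frac12$, $\ell_q\in\{0,1\}$. They have opposite signs and carry the lines $\mathcal O$ and $\mathcal O(-D_q)=L_q$. So the class is $\pm[L_q\xrightarrow{x_q}\mathcal O]$.

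Pulling back by the section $x_q=\bar F_q$ gives
$$\pm\bigotimes_q[\mathcal O\xrightarrow{F_q}L_q].$$
This is $\pm L$ times the Thom class of $Y$. ∎

**Proof of Theorem B(3).** Line bundles generate $K^0(\mathbb P)$, and monodromy preserves intersection numbers. By (4.3) and Lemma 6.1, it suffices to treat $\gamma=\Xi(\alpha)$.

The cycle $\check\rho_*\Xi$ lies in the open torus $\check T\subset\check X$, so the classes $c_1(\check L_q)$ annihilate it. As in Lemma 5.1, we may therefore ignore the difference between the two Thom isomorphisms.

Write $g=g_\alpha$ and $\mathbf h=(\frac12,\dots,\frac12)$. Transport from $\alpha$ to $\alpha+\mathbf h$ rotates $g$ to $-g$ without moving $\check Y_\alpha$. The Thom cycles $\{p_q=-\bar g_q\}$ over $[\gamma]$ and $\{p_q=\bar g_q\}$ over $[\gamma']$ meet exactly over $[\gamma]\cap[\gamma']$. Hence
$$[\gamma]\cdot[\gamma']=\pm\,\check\rho_*\Xi(\alpha+\mathbf h)\cdot\check\rho_*\gamma'.$$
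On the right we use the intersection pairing
$$H_m(\check T,\operatorname{Re}g\le-1)\otimes H_m(\check X,\partial\cup\{\operatorname{Re}g\ge1\})\to\mathbb Q.$$
To define it, first move the two cycles into $\{\operatorname{Re}g<1\}$ and $\{\operatorname{Re}g>-1\}$ respectively, by positive scaling along the fibres. This scaling preserves phases.

Write $\iota_*\Psi_\alpha\gamma'=\sum n_k\mathcal O(-k)$ with each $\mathcal O(k)$ ample. Then $\gamma'$ restricts to $\sum n_k\Theta(\alpha-k)$. By flatness,
$$\check\rho_*\Xi(\alpha+\mathbf h)\cdot\check\rho_*\Theta(\alpha-k)=\check\rho_*\Xi(k+\mathbf h)\cdot\check\rho_*\Theta(0).$$
Since $\sum_ID_i=0$, the class $\Xi(k+\mathbf h)$ is represented by the explicit cycle above. By Lemma 5.2, the intersection number counts its points of trivial phase, that is, those with $\eta\in M$.

At such points all $\ell_i$ lie in $\frac12+\mathbb Z$. The points are therefore interior to the part of $\Xi$ where $t=0$, and they all count with the same sign. They are the $\eta\in M$ with
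$$\langle v_i,\eta\rangle+k_i\ge0\quad(i\in\bar I),\qquad\langle v_q,\eta\rangle+k_q=0\quad(1\le q\le r).$$
Their number is $h^0(\mathbb P,\mathcal O(k))$, which equals $\chi(\mathbb P,\mathcal O(k))$ by Demazure vanishing.

The canonical bundle of $\mathbb P$ is $L^{-1}$. Serre duality now gives
$$[\gamma]\cdot[\gamma']=\pm\chi\big(\mathbb P,(\iota_*\Psi_\alpha\gamma')^\vee\big)=\pm\chi\big(Y,\iota^*L^{-1}\otimes\Psi_\alpha\gamma'\big).$$
By Lemma 6.1, this is the required identity. ∎

## 7. The corollaries

**Proof of Corollary C.** Poincaré duality identifies $K_1(\check Y_a)$ with $K^1(\check Y_a)$. Since $c_1(\check Y_a)=0$, the map $\gamma\mapsto[\gamma]$ becomes the degree three Chern character on $K^1$. This is the pullback of a generator of the third integral cohomology of the infinite unitary group, so it is integral.

Its image is all of $H^3(\check Y_a,\mathbb Z)/\mathrm{tors}$. Indeed, the only possible Atiyah–Hirzebruch differential from $H^3$ has torsion image in $H^6=\mathbb Z$, and so vanishes. The equality of period groups now follows from Theorems A and B(2).

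If $b_1(\check Y_a)=0$, then also $b_5(\check Y_a)=0$, and the kernel of $\gamma\mapsto[\gamma]$ is the torsion subgroup. Put $\operatorname{mir}E=\pm[\Psi_a^{-1}E]$, with the sign from Theorem B(2).

If toric divisors span $H^2(Y,\mathbb Q)$, hard Lefschetz shows that all even rational cohomology of $Y$ is restricted from $\mathbb P$. Theorem B(3) then applies to every pair of classes. ∎

**Proof of Corollary D.** Pushforward to the coarse space is rationally surjective, so the classes $[\gamma]$ span $H_n(\check Y_a,\mathbb Q)$. By Theorems A and B(2), the periods are the functions
$$\chi(\mathbb P,F\otimes B(a)),\qquad F\in\iota_*K^0(Y)\otimes\mathbb C.$$
By Riemann–Roch and Poincaré duality, it suffices to prove that on each sector
$$\iota_*H^*(Y\cap\mathbb P_l)=L_1\cdots L_r\cup H^*(\mathbb P_l).\tag{7.1}$$

The bundle $\bigoplus L_q$ is globally generated. So the universal zero locus of its sections, over their projective parameter space, is a projective bundle over $\mathbb P_l$. We apply Deligne's theorems [De, 4.1.1 and 4.2.6], which hold for projective orbifolds by the decomposition theorem.

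The theorem of the fixed part says that $\iota^*H^*(\mathbb P_l)$ is the monodromy-invariant part of $H^*(Y\cap\mathbb P_l)$. By semisimplicity, it has an invariant complement with no trivial quotient. The monodromy-invariant map $\iota_*$ kills this complement. Hence $\iota_*$ and $\iota_*\iota^*$ have the same image, which is (7.1). ∎

## References

- [AGIS] M. Abouzaid, S. Ganatra, H. Iritani, N. Sheridan, *The Gamma and Strominger–Yau–Zaslow conjectures: a tropical approach to periods*, Geom. Topol. 24 (2020).
- [BB1] V. Batyrev, L. Borisov, *Dual cones and mirror symmetry for generalized Calabi–Yau manifolds*, arXiv:alg-geom/9402002.
- [BB2] V. Batyrev, L. Borisov, *Mirror duality and string-theoretic Hodge numbers*, Invent. Math. 126 (1996).
- [BB3] V. Batyrev, L. Borisov, *On Calabi–Yau complete intersections in toric varieties*, arXiv:alg-geom/9412017.
- [BH] L. Borisov, Z. Han, *On hypergeometric duality conjecture*, arXiv:2301.01374.
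- [BK] V. Batyrev, M. Kreuzer, *Integral cohomology and mirror symmetry for Calabi–Yau 3-folds*, arXiv:math/0505432.
- [BP] V. Buchstaber, T. Panov, *Toric Topology*, AMS, 2015.
- [De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- [DM] C. Doran, J. Morgan, *Algebraic topology of Calabi–Yau threefolds in toric varieties*, arXiv:math/0605074.
- [FLTZ] B. Fang, C.-C. M. Liu, D. Treumann, E. Zaslow, *A categorification of Morelli's theorem*, Invent. Math. 186 (2011).
- [GHHPS] S. Ganatra, A. Hanlon, J. Hicks, D. Pomerleano, N. Sheridan, *Homological mirror symmetry for Batyrev mirror pairs*, arXiv:2406.05272.
- [GKZ] I. Gelfand, M. Kapranov, A. Zelevinsky, *Hypergeometric functions and toric varieties*, Funktsional. Anal. i Prilozhen. 23 (1989).
- [GS] S. Ganatra, N. Sheridan, *The cyclic open-closed map and variations of Hodge structures*, arXiv:2511.04498.
- [Ha] Z. Han, *Central charges in local mirror symmetry via hypergeometric duality*, Adv. Math. (2025), arXiv:2404.16258.
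- [HL] A. Harder, S. Lee, *Irregular Hodge numbers of stacky Clarke mirror pairs*, preprint, 2024.
- [HLY] S. Hosono, B. Lian, S.-T. Yau, *GKZ-generalized hypergeometric systems in mirror symmetry of Calabi–Yau hypersurfaces*, Comm. Math. Phys. 182 (1996).
- [Ho] S. Hosono, *Central charges, symplectic forms, and hypergeometric series in local mirror symmetry*, in Mirror Symmetry V (2006), arXiv:hep-th/0404043.
- [Ir] H. Iritani, *Quantum cohomology and periods*, Ann. Inst. Fourier 61 (2011).
- [Le] T.-J. Lee, *On the hyperplane conjecture*, arXiv:2610.26186.
- [LZ] B. Lian, M. Zhu, *On the hyperplane conjecture for periods of Calabi–Yau hypersurfaces in $\mathbf P^n$*, J. Differential Geom. 118 (2021).
- [MR] D. Matessi, A. Renaudineau, *Mirror symmetry for tropical hypersurfaces and patchworking*, preprint, 2024.
- [RSTZ] H. Ruddat, N. Sibilla, D. Treumann, E. Zaslow, *Skeleta of affine hypersurfaces*, Geom. Topol. 18 (2014).
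- [SST] M. Saito, B. Sturmfels, N. Takayama, *Gröbner Deformations of Hypergeometric Differential Equations*, Springer, 2000.
- [Tr] D. Treumann, *Complex K-theory of mirror pairs*, arXiv:1909.03018.
- [Vo] C. Voisin, *On integral Hodge classes on uniruled or Calabi–Yau threefolds*, Adv. Stud. Pure Math. 45 (2006).
- [Ya] Y. Yamamoto, *Period integrals of hypersurfaces via tropical geometry*, arXiv:2205.00814.
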